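\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pe}{\mathbf{P}}
\newcommand{\Pa}{\overline{\mathbf{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bL}{\overline{\mathcal{L}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\pf}[1]{\smallskip\noindent\textbf{#1:}}
\numberwithin{equation}{section}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{assu}[theo]{\sc Assumption}
\newtheorem{lemm}[theo]{\sc Lemma}
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{defi}[theo]{\sc Definition}
\newtheorem{cor}[theo]{\sc Corollary}
\newtheorem{rmq}[theo]{\sc Remark}

\title[Hyperbolicity for random Lagrangian systems in $\R^d$]{Hyperbolicity of minimisers and exponential synchronisation for random Lagrangian systems in $\R^d$}
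\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.} We study the randomly kicked Hamilton--Jacobi equation
$$
\phi_t+H(\nabla\phi)=\sum_{n\in\Z}F_n(x)\,\delta(t-n),\qquad x\in\R^d,
$$
without any periodicity assumption. The dimension is arbitrary, $H$ is uniformly convex, and the kicks are smooth homogeneous Gaussian fields. We construct stationary solutions with any mean momentum. We prove that all one-sided minimisers of any stationary solution approach each other exponentially fast, at a nonrandom rate. For these minimisers this establishes the contraction conjectured by Bakhtin and Khanin \cite{BK18}. We also show that bounded perturbations of linear or stationary initial potentials are forgotten exponentially fast, and that the closure of the set of shocks has measure zero.

\tableofcontents

\section*{Abbreviations}
\begin{itemize}
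\item a.s.: almost surely
\item i.i.d.: independent identically distributed
\item r.v.: random variable
\end{itemize}

\section*{Introduction}

The subject of this paper is the random Lagrangian
$$
L(v)+F(x,t),\qquad x\in\R^d,
$$
where $L$ is convex and $F$ is a sequence of independent kicks, smooth and statistically homogeneous in $x$. If $H$ is the Legendre--Fenchel transform of $L$, the associated Hamilton--Jacobi equation is
\begin{equation}\label{HJ}
\phi_t+H(\nabla\phi)=F .
\end{equation}
For $H(p)=|p|^2/2$, the field $u=\nabla\phi$ solves the inviscid Burgers equation
$$
u_t+(u\cdot\nabla)u=\nabla F .
$$

On the torus the long-time behaviour of \eqref{HJ} is well understood. The stationary solution exists and is unique \cite{EKMS00,IK03,GIKP05}. Its minimisers are \emph{hyperbolic}: they approach each other exponentially fast in backward time \cite{EKMS00,BK13,KZ17}. From hyperbolicity, Boritchev \cite{Bor18} deduced that on the circle two solutions with the same forcing synchronise exponentially. Iturriaga, Khanin and Zhang \cite{IKZ} obtained exponential convergence for kicks on the torus of any dimension. All these proofs use compactness, which prevents minimisers from moving far apart.

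Much less is known in the whole space. On the line and for quadratic $H$, the stationary solution was shown to exist and to be unique by Bakhtin, Cator and Khanin \cite{BCK14} for a forcing concentrated at Poisson points, and by Bakhtin \cite{Bak16} for kicks; see \cite{BL19} for positive viscosity. For kicks, \cite{Bak16} proves that two minimisers come close along a subsequence of times, and leaves hyperbolicity open. Li \cite{Li26} has recently constructed global solutions for the Burgers equation forced in continuous time, with uniqueness in dimension one. The arguments which bring minimisers together in \cite{BCK14,Bak16} are one-dimensional: like the coalescence theorem of Licea and Newman \cite{LN96}, they use the ordering of curves in the plane. Bakhtin and Khanin \cite[Conjecture 2(4)]{BK18} conjectured that one-sided minimisers with the same slope are asymptotic in every dimension and for general convex Hamiltonians.

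We prove that, in every dimension, the one-sided minimisers of any stationary solution are exponentially asymptotic (Theorem~\ref{main}). The Hamiltonian need not be quadratic, and nothing is assumed about the curvature of the effective Lagrangian. We also obtain a whole-space counterpart of the synchronisation estimate of \cite{Bor18} (Theorem~\ref{sync}), and local regularity of the stationary solution (Corollary~\ref{reg}).

The form of these results has to differ from the periodic one. In \cite{Bor18} the random prefactors have all moments, whereas in $\R^d$ the prefactor in Theorem~\ref{main} is in general not integrable (Remark~\ref{opt}).

\begin{rmq}
We do not prove that the stationary solution is unique, nor that all minimisers with a given slope belong to one stationary solution. These are separate parts of the conjectures in \cite{BK18}. We do not treat white-in-time forcing or positive viscosity.
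\end{rmq}

\section{Notation and setting}

\subsection{Random setting}

\begin{assu}
The function $L$ is of class $C^3$, and for some $\alpha\ge1$ we have $\alpha^{-1}I\le D^2L\le\alpha I$ and $|D^3L|\le\alpha$.
\end{assu}

This is equivalent to the same conditions on $H$, with another constant.

\begin{assu}
We have $F(x,t)=\sum_nF_n(x)\delta(t-n)$. The $F_n$ are the convolutions of independent white noises on $\R^d$ with a smooth function $\rho\ge0$, $\rho\not\equiv0$, supported in the unit ball.
\end{assu}

The covariance $R(x)=\E F_n(x)F_n(0)$ satisfies
\begin{equation}\label{R}
R(0)-R(x)\ge c\min(|x|^2,1).
\end{equation}
Translating each kick by its own nonrandom vector does not change the law of the forcing.

For a white noise $W$ and $f\in L_2$, put $Z(f)=\exp(-W(f)-|f|_2^2/2)$. The Cameron--Martin formula reads
\begin{equation}\label{CM}
\E[Z(f)\Phi(W+f)]=\E\Phi(W),\qquad \E[Z(f)\Phi(W)]=\E\Phi(W-f).
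\end{equation}
The functions $\rho*f$, $f\in C_c^\infty$, are uniformly dense in the space $C_0$ of continuous functions vanishing at infinity. Indeed, the Fourier transform of $\rho$ is nonzero almost everywhere, so no nonzero finite measure annihilates them.

We use three further known results.
\begin{itemize}
\item \emph{Fernique's theorem} \cite{Bog98}. An a.s.\ finite measurable seminorm $Y$ of a Gaussian field satisfies $\E e^{cY^2}<\infty$ for some $c>0$.
\item \emph{Gaussian concentration} \cite{Led01}. If $Y$ is the a.s.\ finite supremum or infimum of a separable Gaussian family with variances at most $s$, then $\E e^{m(Y-\E Y)}\le e^{m^2s/2}$ for all real $m$.
\item \emph{Greedy lattice animals} \cite{CGGK93,Mar02}. Put i.i.d.\ nonnegative weights with all moments finite on $\Z^{d+1}$. The maximal weight of a connected set of $n$ sites containing the origin has expectation $O(n)$.
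\end{itemize}
The last result extends to stationary weights with a finite range of dependence: split the lattice into finitely many classes, on each of which the weights are independent.

\subsection{Functional spaces}

We write $B(x,r)$ for closed balls, $B_r=B(0,r)$, and $Q_z=z+[0,1)^d$ for $z\in\Z^d$. If $x\in Q_z$, then $\fl{x}=z$. We set
$$
|v|_{L_\infty(B_r)/\R}=\inf_{a\in\R}\sup_{B_r}|v-a| .
$$
The class $\mathcal H_b$, $b\in\R^d$, consists of the continuous functions $\phi(x)=b\cdot x+o(|x|)$.

A function $v$ is $a$-\emph{semiconcave} if $v-a|x|^2/2$ is concave, and semiconvex if $-v$ is semiconcave. If an $a$-semiconcave function is bounded on $B_{r+1}$, then its Lipschitz constant and its supergradients on $B_r$ are bounded in terms of $a$ and this bound.

\subsection{Agreements}

The letters $K$ and $c$ denote positive constants which depend only on $d,\rho,\alpha$ and may change from line to line. Other dependences are indicated, as in $K(M)$. The letter $C$ denotes a.s.\ finite r.v.'s. Time intervals consist of integers, and $\Delta\eta_j=\eta_j-\eta_{j-1}$.

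\section{Dynamical objects and stationary solutions}

\subsection{Lagrangian formulation and minimisers}

Between two kicks optimal curves are straight, so a curve is a sequence of points $x(j)$.

\begin{defi}
The action of a curve on $[m,n]$ is
$$
\sum_{m\le j<n}\Big(L\big(x(j+1)-x(j)\big)+F_j(x(j))\Big).
$$
A \textbf{minimiser} has the least action among the curves with the same endpoints. A \textbf{$\phi$-minimiser} minimises the sum of the action and $\phi(x(m))$ among the curves with the same final point $x(n)=x$. The value of this minimum is denoted by $S_m^n\phi(x)$.
\end{defi}

The function $S_m^n\phi$ is the viscosity solution of \eqref{HJ} just before the kick at time $n$, started from $\phi$ just before the kick at time $m$. The minima exist for $\phi\in\mathcal H_b$, since the kicks grow sublinearly. The operators $S_m^n$ have the semigroup property, and $S_m^n\phi$ is $\alpha$-semiconcave.

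\subsection{Stationary solutions}

\begin{defi}
A \textbf{stationary solution} with mean momentum $b$ is a random sequence $\psi_n\in\mathcal H_b$, $n\in\Z$, possibly defined on an enlarged probability space, with the following properties:
\begin{itemize}
\item $\psi_{n+1}=S_n^{n+1}\psi_n$;
\item the sequence $(\psi_n-\psi_n(0),F_n)$ is stationary;
\item $\psi_n-\psi_n(0)$ is independent of $(F_j)_{j\ge n}$.
\end{itemize}
A \textbf{one-sided $\psi$-minimiser} is a curve on $(-\infty,n]$ whose restriction to each $[m,n]$ is a $\psi_m$-minimiser.
\end{defi}

Every stationary measure of \eqref{HJ} on $\mathcal H_b/\R$ gives a stationary solution. Every point is the endpoint of a one-sided $\psi$-minimiser, which can be built step by step.

\begin{prop}\label{exist}
For every $b$ there is a stationary solution with mean momentum $b$. It can be chosen so that the joint law of its increments and of the forcing is invariant under spatial translations.
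\end{prop}

\subsection{Main results and scheme of the proof}\label{scheme}

\begin{theo}\label{main}
There is $\lambda=\lambda(d,\rho,\alpha)>0$ with the following property. Let $\psi$ be any stationary solution, with any mean momentum. Then a.s., for every $r>0$ there is $C_r<\infty$ such that
$$
|x(-n)-\bar x(-n)|\le C_r\,e^{-\lambda n},\qquad n\ge0,
$$
for all one-sided $\psi$-minimisers $x,\bar x$ on $(-\infty,0]$ which end in $B_r$.
\end{theo}

No endpoint is excluded, so the theorem also covers minimisers which end on a shock.

\begin{theo}\label{sync}
Let $\phi^0(x)=b\cdot x$, or let $\phi^0=\psi_0$ for a stationary solution $\psi$. Fix $M,r>0$ and $p\in[1,\infty)$. With probability tending to $1$ as $N\to\infty$, the inequalities
\begin{align*}
|S_0^N\phi^0-S_0^N\bar\phi^0|_{L_\infty(B_r)/\R}&\le e^{-\lambda N},\\
|\nabla S_0^N\phi^0-\nabla S_0^N\bar\phi^0|_{L_p(B_r)}&\le e^{-\lambda N/p}
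\end{align*}
hold simultaneously for all continuous $\bar\phi^0$ with $\sup|\bar\phi^0-\phi^0|\le M$.
\end{theo}

\begin{cor}\label{reg}
For any stationary solution, a.s.\ $\nabla\psi_0$ is locally Lipschitz on an open set whose complement has Lebesgue measure zero.
\end{cor}

\begin{rmq}\label{opt}
For the solutions of Proposition~\ref{exist} we have $\E C_r=\infty$. Indeed, take the (a.s.\ unique) minimisers ending at $y\ne0$ and at $0$. The vectors $x(-n)-y$ and $\bar x(-n)$ have the same law. So if $x(-n)-\bar x(-n)$ is integrable, its mean is $y$ for every $n$.
\end{rmq}

We first normalise the problem. Fix $b$ and let $v_b=\nabla H(b)$. For a curve on $[-N,0]$ and an initial condition $\phi^0$ at time $-N$, reverse time and pass to a moving frame:
\begin{align*}
\eta_j&=x(-j)+jv_b,& V_j(y)&=F_{-j}(y-jv_b),\\
\cL(w)&=L(v_b-w)-L(v_b)+b\cdot w,& g(y)&=\phi^0(y-Nv_b)-b\cdot y .
\end{align*}
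Then $V_j=\rho*W_j$ with independent white noises $W_j$; we write $Z_j(f)$ for the corresponding densities. The function $\cL$ satisfies the same assumption as $L$, and $\cL(0)=0$, $\nabla\cL(0)=0$. Up to an affine function of $\eta_0$, the quantity to be minimised is
$$
\cA(\eta)=\sum_{j=1}^N\big(\cL(\Delta\eta_j)+V_j(\eta_j)\big)+g(\eta_N).
$$
A path which minimises $\cA$ for a given $\eta_0$ is a \emph{$g$-minimiser}. We call a continuous function $g$ \emph{admissible} if $g(y)\ge g(0)-|y|-N$ for all $y$.

\emph{Until Section~\ref{final}, $g$ is nonrandom and admissible, and all estimates are uniform in $g$.}

Let $\gamma$ be the $g$-minimiser with $\gamma_0=0$; we shall see that it is a.s.\ unique. For a perturbation $\xi$ with $\xi_0=0$, its \emph{excess} is $\cE(\xi)=\cA(\gamma+\xi)-\cA(\gamma)\ge0$. We put
$$
\Gamma_M=\{\xi:\ \xi_0=0,\ \cE(\xi)\le M\},\qquad D_j=|\xi_j|\,|\xi_{j+1}| .
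$$
For a sequence of events, $\Pa(E_n)=N^{-1}\sum_n\Pe(E_n)$, the sum running over those $n\in[1,N]$ for which $E_n$ is defined.

There are three key lemmas. The first one replaces compactness: paths with bounded excess stay at a bounded distance from $\gamma$ most of the time.

\begin{lemm}\label{far}
For all $M,\eps>0$ there is $r$ such that, for large $N$,
$$
\Pa\big(\exists\,\xi\in\Gamma_M:\ |\xi_n|>r\big)\le\eps .
$$
\end{lemm}

The second one says that these paths come arbitrarily close to $\gamma$.

\begin{lemm}\label{near}
Fix $M,\delta>0$. With probability tending to $1$, for every $\xi\in\Gamma_M$ every subinterval of $[1,N-1]$ of length at least $N/10$ contains a time $j$ with $D_j<\delta$.
\end{lemm}

The third one turns closeness into exponential closeness. In it, $\gamma+\xi$ is an arbitrary minimiser on $[0,N]$, and $a,a'\in[0,N-1]$. If $\gamma+\xi$ is a $g$-minimiser, we also allow $a'=N$, with the convention $D_N=0$.

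\begin{lemm}\label{expo}
{\rm(i)} For every $\eps>0$ there is $\delta>0$ such that, for large $N$, the following holds for all minimisers with probability at least $1-\eps$. If $D_a+D_{a'}\le\delta$ for some $a\le N/8$ and $a'\ge7N/8$, then
\begin{equation}\label{poly}
D_a+D_{a'}\le N^{-6}\quad\text{for some } a\le N/4 \text{ and } a'\ge3N/4 .
\end{equation}
{\rm(ii)} There is $\lambda=\lambda(d,\rho,\alpha)>0$ such that, with probability at least $1-KN^{-2}$, every minimiser satisfying \eqref{poly} also satisfies
\begin{equation}\label{close}
|\xi_j|\le e^{-\lambda N},\qquad N/3\le j\le2N/3 .
\end{equation}
\end{lemm}

The main difficulty is Lemma~\ref{far}. The heuristic argument of \cite{BK18} is that the actions of two distant paths fluctuate too much to stay within $O(1)$ of each other. But the paths are selected by the noise, and on a tree distant competitors with bounded excess do exist.

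We use the polynomial growth of $\R^d$ to show that the noise can lower the action by a large amount $G$ with probability $e^{-o(G)}$. On the other hand, if distant competitors were common, each further unit of advantage of $\gamma$ over them would cost a fixed factor in probability. These two facts are incompatible.

The first step counts rare favourable regions in space-time, in the spirit of Junk's work on weakly disordered polymers \cite{Jun}. The second is inspired by Kesten's ratio argument for self-avoiding walks \cite{Kes63} and by the exponential gaps of Ruzmaikina and Aizenman \cite{RA05}. Lemma~\ref{expo} adapts two tools from the theory of random Schr\"odinger operators: the Wegner estimate and the IMS localisation formula. The idea that hyperbolicity comes from the nondegeneracy of the minimum is taken from \cite{KZ17}.

\section{Auxiliary results}

\subsection{A priori bounds}

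Put
$$
X_j(x)=1+\sup_y\max_{0\le k\le3}\frac{|D^kV_j(y)|}{1+|y-x|},\qquad X_j=X_j(\gamma_j).
$$
By Fernique's theorem, $\E\exp(c\sup_{Q_z}X_j(\cdot)^2)\le2$ for a small $c$. With this $c$, let
$$
\Xi_n=\sup_{\eta_0=0}\ \sum_{j=1}^n\big(cX_j(\eta_j)^2-|\Delta\eta_j|\big)\ge0 .
$$
Summing over all sequences of cubes and using independence in time, we get
\begin{equation}\label{Xi}
\E e^{\Xi_n}\le K^n .
\end{equation}
Since $|V_j(x)|\le X_j(x)^2$, every path with $\eta_0=0$ satisfies
\begin{equation}\label{coer}
\sum_{j=1}^n\big(\cL(\Delta\eta_j)+V_j(\eta_j)\big)\ge c\sum_{j=1}^n|\Delta\eta_j|^2-K(n+\Xi_n).
\end{equation}
Comparing $\gamma$ with the constant path and using admissibility, we obtain
\begin{equation}\label{apr}
\sum_{j=1}^N\big(|\Delta\gamma_j|^2+X_j^2\big)\le K(N+\Xi_N).
\end{equation}

The minimiser $\gamma$ is a.s.\ unique. Indeed, if $W_j$ is replaced by $W_j+sf$, then $\min\cA$ is concave in $s$. It is therefore differentiable at almost every $s$, and by \eqref{CM} it is a.s.\ differentiable at $s=0$. So $(\rho*f)(\gamma_j)$ is the same for all minimisers, and countably many such functions separate points.

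The next lemma says that $\gamma$ seldom meets rare events.

\begin{lemm}\label{rare}
Let $1\le\ell\le N$. For $z,z'\in\Z^d$, let $E_n(z,z')$ be events of probability at most $p<1$ which depend only on $W_{n+1},\dots,W_{n+\ell}$. Then
$$
\Pa\big(E_n(\fl{\gamma_n},\fl{\gamma_{n+\ell}})\big)\le K\,\frac{\log(2\ell)}{\log(1/p)} .
$$
\end{lemm}

\pf{Proof} Let $n_0<\dots<n_k$ be the times in $[1,N]$ with a given residue modulo $\ell$. By independence,
\begin{multline*}
\E\sum_{z_0,\dots,z_k}\exp\Big(\log(1/p)\sum_{i<k}\one_{E_{n_i}(z_i,z_{i+1})}
-\frac{|z_0|+\sum_i|\Delta z_i|}{\ell}\Big)\\
\le(K\ell^d)^{k+1}.
\end{multline*}
Keep only the term $z_i=\fl{\gamma_{n_i}}$, and apply Jensen's inequality and \eqref{apr}. The sum of the probabilities over this residue class is then at most $K(N/\ell)\log(2\ell)/\log(1/p)$. Sum over the classes. \qed

\smallskip
Suppose that $Y_n(z)$ are finite, identically distributed r.v.'s which depend only on $W_{n+1},\dots,W_{n+\ell}$. By the lemma, $Y_n(\fl{\gamma_n})$ and $Y_n(\fl{\gamma_{n+\ell}})$ are tight under $\Pa$, uniformly in $N$. We call this \emph{tightness of local variables}. It applies in particular to $X_n$.

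\subsection{The excess}

Define the Taylor remainders
\begin{align*}
l_j(w)&=\cL(\Delta\gamma_j+w)-\cL(\Delta\gamma_j)-\nabla\cL(\Delta\gamma_j)\cdot w,\\
q_j(x)&=V_j(\gamma_j+x)-V_j(\gamma_j)-\nabla V_j(\gamma_j)\cdot x,\qquad j<N,\\
q_N(x)&=(V_N+g)(\gamma_N+x)-(V_N+g)(\gamma_N)+\nabla\cL(\Delta\gamma_N)\cdot x .
\end{align*}
The Euler--Lagrange equations for $\gamma$ give
\begin{equation}\label{E}
\cE(\xi)=\sum_{j=1}^N\big(l_j(\Delta\xi_j)+q_j(\xi_j)\big).
\end{equation}
We use \eqref{E} as the definition when $\xi_0\ne0$. In that case
$$
\cA(\gamma+\xi)-\cA(\gamma)=\cE(\xi)-\nabla\cL(\gamma_1)\cdot\xi_0 .
$$
The function $l_j$ is convex, $|w|^2/(2\alpha)\le l_j(w)\le\alpha|w|^2/2$, and $|q_j(x)|\le4X_j|x|^2$ for $j<N$. Since $|l_j(x+y)-l_j(x)-l_j(y)|\le\alpha|x||y|$, we have
\begin{equation}\label{split}
\big|\cE(\xi)-\cE(\xi\one_{[0,j]})-\cE(\xi\one_{(j,N]})\big|\le\alpha D_j .
\end{equation}

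If $\gamma+\xi$ is a minimiser, then replacing $\xi$ by $0$ on $(a,a']$ cannot decrease $\cE$. By \eqref{split}, this gives
\begin{equation}\label{trunc}
\cE(\xi\one_{(a,a']})\le\alpha(D_a+D_{a'}).
\end{equation}
For a $g$-minimiser this also holds with $a'=N$ and $D_N=0$.

The following is a version of Mather's Lipschitz estimate.

\begin{lemm}\label{lip}
If $\xi\in\Gamma_M$ and $1\le j<N$, then $|\xi_{j\pm1}|\le KX_j(|\xi_j|+\sqrt M)$.
\end{lemm}

\pf{Proof} Let $\xi^+=\xi\one_{(j,N]}$. Change its value at time $j$ from $0$ to $s\xi_{j+1}$, where $0<s<1$. The excess remains nonnegative, so by convexity of $l_{j+1}$,
$$
0\le\cE(\xi^+)+KX_js^2|\xi_{j+1}|^2-s\,l_{j+1}(\xi_{j+1}).
$$
The choice $s=c/X_j$ gives $\cE(\xi^+)\ge c|\xi_{j+1}|^2/X_j$. In the same way $\cE(\xi\one_{[0,j)})\ge c|\xi_{j-1}|^2/X_j$. By \eqref{split},
$$
M\ge\frac{c}{X_j}\big(|\xi_{j-1}|^2+|\xi_{j+1}|^2\big)-\alpha|\xi_j|\big(|\xi_{j-1}|+|\xi_{j+1}|\big),
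$$
and the claim follows. \qed

\subsection{The effective Lagrangian}

Let $A_{s,t}(x,y)$ be the minimum of $\sum_{s<j\le t}(\cL(\Delta\eta_j)+V_j(\eta_j))$ over the paths with $\eta_s=x$ and $\eta_t=y$. The function $A_{s,t}(x,y)-V_t(y)$ is independent of $V_t$ and is $2\alpha$-semiconcave in $(x,y)$. The means $a_n(y)=\E A_{0,n}(0,y)$ are subadditive in $(n,y)$, and by \eqref{coer},
\begin{equation}\label{an}
c|y|^2/n-Kn\le a_n(y)\le\alpha|y|^2/(2n).
\end{equation}
Hence $\bL(v)=\lim_n a_n(nv)/n=\inf_n a_n(nv)/n$ exists and is convex.

\begin{lemm}\label{shape}
The function $\bL$ is $\alpha$-semiconcave, hence of class $C^1$, and the limit defining it is locally uniform. Fix $\delta,\bar v>0$. For large $n$ and $|z'-z|\le\bar vn$,
$$
\Pe\Big(\exists\,x\in Q_z,\ y\in Q_{z'}:\ A_{0,n}(x,y)\le n\bL\Big(\frac{y-x}n\Big)-\delta n\Big)\le e^{-c\delta^2n}.
$$
\end{lemm}

\pf{Proof} We use the shear argument of Bakhtin and Dow \cite{BD25}. Translate both the optimal path and the kick at time $j$ by $\pm je$. The law of the kicks and the potential part of the action are unchanged. So
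$$
a_n(n(v+e))+a_n(n(v-e))-2a_n(nv)\le\alpha n|e|^2 .
$$
Thus the functions $a_n(nv)/n$ are $\alpha$-semiconcave and locally equi-Lipschitz, which gives the first claim.

On $Q_z\times Q_{z'}$, the semiconcave function $A_{0,n}(x,y)-V_n(y)$ is at least its minimum over the vertices minus $K$. Apply Gaussian concentration at the vertices, where the variances are at most $nR(0)$, and to $\sup_{Q_{z'}}|V_n|$. \qed

\pf{Proof of Proposition~\ref{exist}} We take a weak limit of time averages, as in the construction of Busemann functions in \cite{DH14}. It suffices to find, in the moving frame, functions $\Psi_j(x)=o(|x|)$, $j\in\Z$, with
\begin{equation}\label{rec}
\Psi_j(x)=\min_y\big(A_{j,j+1}(x,y)+\Psi_{j+1}(y)\big).
\end{equation}
The joint law of $V$ and of the increments of $\Psi$ should be invariant under $\Z\times\R^d$, and $\Psi_j-\Psi_j(0)$ should be independent of $(V_i)_{i\le j}$.

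Let $\mu=\min\bL$. Put $\Psi^n_j(x)=\min_yA_{j,n}(x,y)$ for $j<n$, and $\Psi^n_j=0$ otherwise. The mean of $\Psi_j^n(x)$ depends only on $n-j$. By \eqref{Xi}, \eqref{coer} and Lemma~\ref{shape}, it is at least $\mu(n-j)-o(n-j)$.

Choose $n$ uniformly in $[1,n_0]$ and let $n_0\to\infty$. The r.v.
$$
\big(A_{j,j+1}(x,y)+\Psi^n_{j+1}(y)-\Psi^n_j(x)\big)\one_{n>j}
$$
is nonnegative, and by telescoping its mean is at most $\cL(y-x)-\mu+o(1)$. So the values of $\Psi^n-\Psi_0^n(0)$ are tight. By semiconcavity these functions are tight for locally uniform convergence. Let $(V,\Psi)$ be a limit in law.

It has the required invariance and independence. It satisfies \eqref{rec} because the optimal $y$ stays bounded: $-\nabla\cL(y-x)$ is a supergradient of $\Psi^n_j$ at $x$. By Fatou's lemma the increments of $\Psi$ are integrable, and $-\E\Psi_1(v)\ge\mu$ for all $v$.

For $(j,z)\in\Z^{1+d}$, the ratio $-\Psi_{kj}(kz)/k$ converges a.s.\ and in $L_1$ by the ergodic theorem. A lattice translation changes the numerator by $o(k)$ in probability. So the limit is the conditional expectation of $-\Psi_j(z)$ given the invariant $\sigma$-algebra, and it has the form $aj+p\cdot z$ with random $a,p$.

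Since $-\Psi_n(nv)\le A_{0,n}(0,nv)$, we have $a+p\cdot v\le\bL(v)$ for all $v$. On the other hand $\E(a+p\cdot v)\ge\mu$ on $\Z^d$, so $\E p=0$ and $\E a\ge\mu$. Hence the affine function $a+p\cdot v$ a.s.\ touches $\bL$ at a minimum point. As $\bL$ is differentiable, $p=0$.

Finally, fix $\eps>0$. For large $|x|$ let $k=\lceil\eps|x|\rceil$ and $z=\fl{x/k}$, so that $z$ ranges over a finite set. The straight paths from $(-k,kz)$ to $(0,x)$ and from $(0,x)$ to $(k,kz)$ have speed at most $\sqrt d$. By \eqref{Xi} and the Borel--Cantelli lemma, their actions are eventually at most $Kk$. Then
$$
\Psi_{-k}(kz)-Kk\le\Psi_0(x)\le\Psi_k(kz)+Kk .
$$
So $\limsup|\Psi_0(x)|/|x|\le(K+|a|)\eps$, and $\eps$ is arbitrary. \qed

\section{Proof of Lemma~\ref{far}}

\subsection{Lowering the action is cheap}

For $v\in\R^d$ define the \emph{gain}
$$
T_{s,t}(x,y)=(t-s)\bL(v)+\nabla\bL(v)\cdot\big(y-x-(t-s)v\big)-A_{s,t}(x,y).
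$$
It is superadditive under concatenation, and $\E T_{0,n}(0,nv)=o(n)$. The gain of an individual path is defined in the same way.

\begin{lemm}\label{tail}
For every $v$ and $\eps>0$ there are $n\ge1$, $y\in\R^d$ and $G>0$ such that $\Pe(T_{0,n}(0,y)>G)>e^{-\eps G}$.
\end{lemm}

\pf{Proof} Let $m_*<\infty$ be the infimum of those $\eps$ for which the claim holds, and suppose that $m_*>0$. Then
\begin{equation}\label{mom}
\sup_{n,y}\E e^{m'T_{0,n}(0,y)}<\infty\qquad\text{for }0<m'<m_* .
\end{equation}
Fix $m<m_*<m_1$ with $m>m_1d/(d+1)$. Below, $K'$ and $c'$ are constants which do not depend on the large parameters $s,n,i$.

\emph{Step 1.} We claim that for some $\bar v$ and all large $s$,
\begin{equation}\label{conn}
\int_{|y|\le\bar vs}\E e^{mT_{0,s}(0,y)}\,dy\ge c' .
\end{equation}
Put $T^\circ_{s,t}(x,y)=T_{s,t}(x,y)+V_t(y)$ and $w(y)=\E e^{mT^\circ_{0,s}(0,y)}$. By independence, $w(y)\le\E e^{mT_{0,s}(0,y)}$.

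Cut the optimal path from $(0,0)$ to $(ns,nsv)$ at the multiples of $s$. With $y_0=0$ and $y_n=nsv$, the function $\sum_{a=1}^nT^\circ_{(a-1)s,as}(y_{a-1},y_a)$ is $4\alpha$-semiconvex in $(y_1,\dots,y_{n-1})$. Jensen's inequality on the unit cube centred at the cut points shows that $e^{mT_{0,ns}(0,nsv)}$ is at most
$$
K'^n\int\prod_{a=1}^n\exp\Big(mT^\circ_{(a-1)s,as}(y_{a-1},y_a)+m\sup_{B(y_a,\sqrt d)}|V_{as}|\Big)\,dy_1\dots dy_{n-1}.
$$
All terms in the exponents are independent. Taking expectations, we get $e^{-o(n)}\le K'^n|w|_\infty|w|_1^{n-1}$, whence $|w|_1\ge1/K'$.

By \eqref{an} and Gaussian concentration, $\E e^{mT_{0,s}(0,y)}\le\exp(K's-c'|y|^2/s)$. So the region $|y|>\bar vs$ is negligible for large $\bar v$, and \eqref{conn} follows.

\emph{Step 2.} Choose $n_1,y_1,G_1$ with $\Pe(T_{0,n_1}(0,y_1)>G_1)>e^{-m_1G_1}$. This remains true if the paths are confined to a large ball. The resulting event depends on the noise in a bounded region. Its probability is $e^{-m_2G_1}$ with $0<m_2<m_1$. Fix an integer $k$ with
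\begin{equation}\label{kk}
k\Big(m-\frac{m_2d}{d+1}\Big)>m_2 .
\end{equation}

Let $i$ be large and $G=iG_1$. Call a site $\zeta\in\Z\times\R^d$ \emph{lucky} if the translates of our event by $\zeta+a(n_1,y_1)$, $0\le a<i$, all occur. This has probability $q=e^{-m_2G}$. It provides a path with gain at least $G$ from $\zeta$ to $\zeta'=\zeta+i(n_1,y_1)$.

Put $\tau=\fl{q^{-1/(d+1)}}$ and $\zeta_0'=(0,0)$. Consider the chains $\zeta_1,\dots,\zeta_k$ with
$$
\zeta_a-\zeta_{a-1}'\in[\tau,2\tau)\times B_{2\bar v\tau}.
$$
Write $T(\cdot,\cdot)$ for the gain between two sites. By superadditivity,
$$
\prod_{a=1}^ke^{mT(\zeta'_{a-1},\zeta_a)+mG}\,\one_{\zeta_a\text{ lucky}}
\le e^{mT(\zeta_0',\zeta_k')}\prod_{a<k}\one_{\zeta_a\text{ lucky}} .
$$
Integrate over the chains (counting measure in time, Lebesgue measure in space) and take expectations. The $2k$ random factors on the left depend on disjoint time intervals. By \eqref{conn}, the left side gives at least $(c'\tau qe^{mG})^k$.

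All the sites lie in a box of measure at most $K'\tau^{d+1}\le K'/q$. Let $\mathcal N$ be the measure of the set of lucky sites in this box, so that $\E\mathcal N\le K'$. Luck at $\zeta$ is independent of luck at $j$ given sites, unless $\zeta$ lies in a set of measure at most $K'ij$. Hence
$$
\E\mathcal N^{j+1}\le K'(1+ij)\,\E\mathcal N^j ,
$$
and each $L_j$ norm of $\mathcal N$ is $O(i)$. By H\"older's inequality and \eqref{mom}, the right side gives at most $K'i^k/q$. We conclude that
$$
\exp\Big(k\Big(m-\frac{m_2d}{d+1}\Big)G\Big)\le K'i^ke^{m_2G}.
$$
As $i\to\infty$, this contradicts \eqref{kk}. \qed

\begin{lemm}\label{cheap}
For all $\eps,\bar v>0$ there is $\delta>0$ such that the following holds for all large $\ell$ and all $|v|\le\bar v$. With probability at least $e^{-\eps\delta\ell}$, some path from $(0,0)$ to $(\ell,\ell v)$ stays in $B_{\ell^2}$ and has action at most $\ell\bL(v)-2\delta\ell$.
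\end{lemm}

\pf{Proof} Apply Lemma~\ref{tail} with $\eps/5$. Since $\bL$ is $C^1$, a triple $(n_1,y_1,G_1)$ which works for $v$ also works nearby. So finitely many triples serve all $|v|\le\bar v$.

Concatenate $i=\lceil4\delta\ell/G_1\rceil$ copies of the corresponding event. This gives a gain of at least $4\delta\ell$ with probability at least $e^{-\eps(4\delta\ell+G_1)/5}$.

Complete the path optimally to $(\ell,\ell v)$. The mean velocity on this last part is $v+O(\delta)$. By Lemma~\ref{shape}, its expected gain is at least $-O(\delta^2)\ell-o(\ell)$, which exceeds $-\delta\ell$ if $\delta$ is small. Its gain is independent of the first part, and exceeds $-2\delta\ell$ with probability tending to $1$.

Finally, by \eqref{coer} a path with such an action can leave $B_{\ell^2}$ only if $\Xi_\ell\ge c\ell^3$. By \eqref{Xi} this has negligible probability. \qed

\subsection{Counting the competitors}

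For $t,s>0$, take a smooth function $\chi$ with $\one_{B_{s+1}}\le\chi\le\one_{B_{s+2}}$ and put $f=t\chi/\int\rho$. Then
$$
t\one_{B_s}\le\rho*f\le t\one_{B_{s+3}} .
$$
We call $f$ a \emph{plateau} of height $t$ and radius $s$, and write $f_y=f(\cdot-y)$.

\begin{lemm}\label{count}
Let $\mathcal Z_n$ be the set of $z$ such that $\gamma_n+\xi_n\in Q_z$ for some $\xi\in\Gamma_M$. Then $\sum_{n=1}^N\E\,\#\mathcal Z_n\le K(M)N$.
\end{lemm}

\pf{Proof} Let $f$ be a plateau of height $M+1$ and radius $\sqrt d$. If $z\in\mathcal Z_n$ and we replace $W_n$ by $W_n-f_z$, then at time $n$ the new minimiser is within distance $\sqrt d+3$ of $z$. By \eqref{CM},
$$
\sum_n\E\,\#\mathcal Z_n\le\E\sum_n\ \sum_{|z-\gamma_n|\le\sqrt d+3}Z_n(f_z).
$$
The double sum has at most $KN$ terms. Let $\Omega_s$ be the event $(s-1)N\le\sum_j|\Delta\gamma_j|<sN$. On $\Omega_s$, the indices $(n,z)$ lie in a connected set of at most $KsN$ sites which contains the origin.

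Apply the Cauchy--Schwarz inequality and the lattice animal bound for the weights $Z_n(f_z)^2$. The contribution of $\Omega_s$ is at most $K(M)N\sqrt{s\Pe(\Omega_s)}$. By \eqref{Xi} and \eqref{apr}, the sum over $s\ge1$ is at most $K(M)N$. \qed

\subsection{Exclusion of distant competitors}

We now prove Lemma~\ref{far}, with $18\eps$ in place of $\eps$. We may assume that $\eps$ is small. Put $t=M+1$.

\emph{Step 1: a block where the action can be lowered.} Choose $\bar v$ large, and take $\delta$ from Lemma~\ref{cheap} applied with $\eps/t$. Then choose $\ell$ large, and then $M'\ge M$ large. Put $k=\lceil\delta\ell/t\rceil-1$, so that $kt<\delta\ell\le(k+1)t$. Let $E_n$ be the event that
\begin{align*}
&\sum_{n<j\le n+\ell}|\Delta\gamma_j|\le\bar v\ell,\\
&A_{n,n+\ell}(\gamma_n,\gamma_{n+\ell})\ge\ell\,\bL\big((\gamma_{n+\ell}-\gamma_n)/\ell\big)-\delta\ell,\\
&\sum_{n<j\le n+\ell}\big|\rho*(\one_{B(\fl{\gamma_n},2\ell^2)}W_j)\big|_\infty\le M'/2 .
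\end{align*}
By \eqref{apr} and Lemmas~\ref{rare} and~\ref{shape}, the choices can be made so that $\Pa(E_n^c)\le\eps$.

Let $W^z$ be the noise obtained by resampling $W_{n+1},\dots,W_{n+\ell}$ independently inside $B(z,2\ell^2)$. Fix $W\in E_n$ with $\fl{\gamma_n}=z$. We claim that, with conditional probability at least $\frac12e^{-\eps(k+1)}$:
\begin{itemize}
\item[(a)] for the noise $W^z$, some path from the origin has action at most $\cA(\gamma)-\delta\ell$;
\item[(b)] the resampling changes the action of every path by at most $M'$.
\end{itemize}
For (a), replace the part of $\gamma$ in the block by the path of Lemma~\ref{cheap}, which sees only the new noise. For (b), choose $M'$ so large that the new noise violates the third bound defining $E_n$ with probability at most $\frac12e^{-\eps(k+1)}$.

\emph{Step 2: the remaining parameters.} For each $r\ge1$ we make the following choices, in this order. Let $r_1=dr/\eps$, and let $f$ be a plateau of height $t$ and radius $r_1$. By tightness of local variables, choose $a$ with
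\begin{equation}\label{cut}
\Pa\Big(\sup_{y\in B(\gamma_j,r_1)}Z_j(f_y)\,e^{|f|_2^2}>a\Big)\le\eps .
\end{equation}
Choose an integer $m\ge k^2a^k$, and put $J=(n+\ell,n+\ell+m]$. Choose $a'$ with
\begin{equation}\label{tame}
\Pa\Big(\max_{n<j\le n+\ell+m}X_j>a'-|\rho*f|_{C^3}\Big)\le\eps .
\end{equation}
For $n+\ell+m<N$, let $E_n'$ be the part of $E_n$ on which this maximum is at most $a'$. By Lemma~\ref{lip} there is a constant $\Theta$ such that on $E_n'$,
\begin{equation}\label{prop}
|\xi_j|\le\Theta(|\xi_{j'}|+1)\quad\text{for all }\xi\in\Gamma_{M'}\text{ and } j,j'\in(n,n+\ell+m].
\end{equation}
Put $r'=r+\Theta(4\ell^2+1)$. Let $U_j$ be the event that no $\xi\in\Gamma_{M'}$ satisfies $r<|\xi_j|\le r'$.

Starting from $r=1$, iterate the map $r\mapsto r'+2\sqrt d$. A unit cube meets at most one of the resulting annuli. By Lemma~\ref{count}, one of the first $\lceil K(M')/\eps\rceil$ values of $r$ satisfies
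\begin{equation}\label{U}
\Pa(U_j^c)\le\eps .
\end{equation}
We fix this value. It may depend on $N$ and $g$, but it belongs to a fixed finite set. Define
$$
Y_j=\frac{\one_{U_j}}{|B_{r_1}|}\int_{B(\gamma_j,r_1)}\min\big(Z_j(f_y),a\big)\,dy,\qquad Y=\frac1m\sum_{j\in J}Y_j .
$$

\emph{Step 3: an upper bound for $Y$.} Fix distinct $j_1,\dots,j_k\in J$, and also $z$ and $y_1,\dots,y_k$. Let $\widetilde W$ be obtained from $W^z$ by adding $f_{y_i}$ at the time $j_i$, for each $i$. Let $\tilde\gamma$ be its minimiser. By \eqref{CM}, under the density $\prod_iZ_{j_i}(f_{y_i})$ the noise $\widetilde W$ has the original law of $W$.

Suppose that $E_n'$, (a), (b) and all the $U_{j_i}$ hold, that $\fl{\gamma_n}=z$, and that $|\gamma_{j_i}-y_i|\le r_1$ for all $i$. The plateaus increase every action by an amount between $0$ and $kt<\delta\ell$. So, by (a), the new minimal action is less than $\cA(\gamma)$. A path which avoids the resampled region has new action at least $\cA(\gamma)$. Therefore
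\begin{equation}\label{loc1}
\min_{n<j\le n+\ell}|\tilde\gamma_j-z|\le2\ell^2+1 .
\end{equation}
In particular, $\tilde\gamma$ is within $4\ell^2$ of $\gamma$ at some time in the block. By (b), $\tilde\gamma-\gamma\in\Gamma_{M'}$ for the original noise. Then \eqref{prop} gives $|\tilde\gamma_{j_i}-\gamma_{j_i}|\le r'$, and $U_{j_i}$ improves this bound to $r$. Hence
\begin{equation}\label{loc2}
|\tilde\gamma_{j_i}-y_i|\le r_1+r,\qquad 1\le i\le k .
\end{equation}

For a given $\tilde\gamma$, at most $K\ell^{2d+1}$ points $z$ satisfy \eqref{loc1}, and the $(y_i)$ satisfying \eqref{loc2} have volume $|B_{r_1+r}|^k$. Summing over $z$ and integrating over the $y_i$, we obtain
$$
\tfrac12e^{-\eps(k+1)}\,\E\Big[\one_{E_n'}\prod_iY_{j_i}\Big]\le K\ell^{2d+1}(1+r/r_1)^{dk}.
$$
Since $k$ grows linearly in $\ell$, the expectation is at most $e^{3\eps k}$ for large $\ell$. In the expansion of $Y^k$, the terms with a repeated index contribute at most $k^2a^k/m\le1$. Thus
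\begin{equation}\label{up}
\E[\one_{E_n'}Y^k]\le e^{4\eps k}.
\end{equation}

\emph{Step 4: a lower bound for $Y$.} Let $O_j$ be the event that every $\xi\in\Gamma_M$ satisfies $|\xi_j|\le2r_1+3$. Put $E_n''=E_n'\cap\bigcup_{j\in J}O_j$.

Fix $j\in J$ and $y$. Suppose that $E_n$ and $U_j$ hold, that the events in \eqref{cut} and \eqref{tame} fail, and that $|\gamma_j-y|\le r_1$. Replace $W_j$ by $W_j-f_y$. The action of $\gamma$ decreases by $t$, and no action decreases by more. So $\gamma$ is still the minimiser and no excess decreases. The excess of a path outside $B(y,r_1+3)$ at time $j$ increases by $t>M$.

Consequently the new noise belongs to $E_n''\cap U_j$ and satisfies $Z_j(f_y)\le a$. Apply the second formula in \eqref{CM} and integrate over $y$. It follows that $\E[\one_{E_n''}Y_j]$ is at least the probability that $E_n\cap U_j$ holds and the events in \eqref{cut} and \eqref{tame} fail. Averaging over $j$ and $n$ and using \eqref{U}, we get for large $N$
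$$
\frac1N\sum_n\E[\one_{E_n''}Y]\ge1-5\eps .
$$

By H\"older's inequality and \eqref{up}, the left side is at most $e^{4\eps}\,\Pa(E_n'')^{1-1/k}$. Since $k\ge2$, we obtain $\Pa(E_n'')\ge1-18\eps$. On $E_n''$, \eqref{prop} gives $|\xi_{n+1}|\le\Theta(2r_1+4)$ for all $\xi\in\Gamma_M$. Taking the largest of the finitely many possible values of this radius proves the lemma. \qed

\section{Proof of Lemma~\ref{near}}

Let $P_j(x)$ be the minimum of $q_j(x)+\sum_{i>j}(l_i(\Delta\xi_i)+q_i(\xi_i))$ over all $\xi$ with $\xi_j=x$; here $q_0=0$. The \emph{defects}
$$
e_j(\xi)=q_j(\xi_j)+l_{j+1}(\Delta\xi_{j+1})+P_{j+1}(\xi_{j+1})-P_j(\xi_j),\qquad 0\le j<N,
$$
are nonnegative. If $\xi_0=0$, their sum is $\cE(\xi)$.

Fix a small $\eps>0$, take $r$ from Lemma~\ref{far}, and put $\kappa=\min(\delta,1)/(30(r+1))$. For $\ell\ge1$ and $2\le n<N-\ell$, let $E_n$ be the event that some $\xi$ satisfies
\begin{equation}\label{esc}
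|\xi_n|\le r,\qquad\sum_{n\le j<n+\ell}e_j(\xi)\le\kappa,\qquad\min_{n\le j<n+\ell}D_j\ge\delta .
\end{equation}
We shall show that $\Pa(E_n)\le3\eps$ for a suitable $\ell$ and all large $N$.

This implies the lemma. Indeed, with probability at least $1-80\eps$, there are at most $N/20$ times at which $E_n$ or the event in Lemma~\ref{far} occurs. For a given $\xi\in\Gamma_M$, the middle condition in \eqref{esc} fails for at most $\ell M/\kappa$ values of $n$. So for large $N$, every interval of length $N/10$ contains a block $[n,n+\ell)$ on which the last condition in \eqref{esc} must fail.

\emph{Step 1: an event which is necessarily rare.} Let $w_j$ be the diameter of $\{\xi_j:\ \xi\in\Gamma_{3\kappa}\}$. Let $E_n'$ be the event that
$$
w_{n-1}w_n<\delta\le w_jw_{j+1}\quad\text{for all } n\le j<n+\ell .
$$
Two occurrences of this event are more than $\ell$ apart, so $\Pa(E_n')\le2/\ell$. We shall turn $E_n$ into $E_n'$ by modifying two kicks, at a cost which does not depend on $\ell$.

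\emph{Step 2: the modification.} Choose $a$ with $\Pa(X_n>a)\le\eps$. Suppose that $E_n$ holds and that $X_n\le a$. The function $\beta(x)=l_n(x)+P_n(x)$ is the least excess of a perturbation which vanishes before time $n$ and equals $x$ at time $n$. We have $0\le\beta(x)\le Ka|x|^2$, and $\beta-q_n$ is $2\alpha$-semiconcave. So $\beta$ is $K(a,r)$-Lipschitz on $B_{r+1}$.

Fix a smooth $\chi$ with $\one_{B_r}\le\chi\le\one_{B_{r+1}}$. Add to $V_{n-1}$ and $V_n$, respectively, the functions
\begin{equation}\label{pert}
-\Lambda\big(1-|\cdot-\gamma_{n-1}|\big)_+,\qquad-\big(\chi(\beta+1)\big)(\cdot-\gamma_n),
\end{equation}
where $\Lambda$ is a constant. Up to an additive constant, the action of $\gamma+\zeta$ with $\zeta_0=0$ becomes
$$
\cE^*(\zeta)=\cE(\zeta)-(\chi\beta)(\zeta_n)+\Lambda\min(|\zeta_{n-1}|,1)+1-\chi(\zeta_n).
$$
By \eqref{split}, $\cE(\zeta)\ge\max(0,\beta(\zeta_n)-\alpha|\zeta_{n-1}||\zeta_n|)$. So if $\Lambda=K(a,r)$ is large enough,
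\begin{equation}\label{star}
\cE^*(\zeta)\ge\min(|\zeta_{n-1}|,1)+1-\chi(\zeta_n).
\end{equation}
Moreover $\cE^*(0)=0$. Let $\zeta^*$ vanish before time $n$, coincide on $[n,n+\ell]$ with the $\xi$ in \eqref{esc}, and continue optimally afterwards. Then $\cE^*(\zeta^*)\le\kappa$.

Now replace each function in \eqref{pert} by any uniform $\kappa/2$-approximation. The new excess of each path $\gamma+\zeta$ is within $2\kappa$ of $\cE^*(\zeta)$. So $\gamma$ and $\gamma+\zeta^*$ both have new excess at most $3\kappa$. This gives $w_jw_{j+1}\ge\delta$ for $n\le j<n+\ell$.

By \eqref{star}, every path $\gamma+\zeta$ with new excess at most $3\kappa$ satisfies
\begin{equation}\label{loc3}
|\zeta_{n-1}|\le5\kappa,\qquad|\zeta_n|\le r+1 .
\end{equation}
Hence $w_{n-1}w_n\le20\kappa(r+1)<\delta$, and $E_n'$ holds for the new kicks.

\emph{Step 3: the cost.} Centre the two functions \eqref{pert} at $z=\fl{\gamma_{n-1}}$ and $z'=\fl{\gamma_n}$. The resulting pair lies in a compact subset of $C_0\times C_0$ which depends only on $a$ and $r$. So the approximations can be taken from a fixed finite list of pairs $(\rho*f,\rho*f')$ with $f,f'\in C_c^\infty$.

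By tightness of local variables there is $c'>0$ such that, outside events of $\Pa$-measure at most $\eps$, we have $Z_{n-1}(f_z)Z_n(f'_{z'})\ge c'$ for all pairs in the list. Partition what remains of $E_n\cap\{X_n\le a\}$ according to $z$, $z'$ and the pair used. By \eqref{CM}, the shifted image of each part has at least $c'$ times the probability of that part.

All these images lie in $E_n'$. They overlap with bounded multiplicity, because by \eqref{loc3} the new minimiser determines $z$ and $z'$ up to a bounded error. Therefore
$$
\Pa(E_n)\le2\eps+K'\,\Pa(E_n')\le2\eps+2K'/\ell,
$$
where $K'$ does not depend on $\ell$, $N$ or $g$. It remains to take $\ell$ large. \qed

\section{Proof of Lemma~\ref{expo}}

\subsection{Nondegeneracy of the minimum}

Let $J\subset I\subset[1,N]$ be intervals. We say that $J$ is \emph{$t$-stable within $I$} if
$$
\cE(\zeta)\ge t\sum_{j\in J}\big(R(0)-R(\zeta_j)\big)\quad\text{for all $\zeta$ supported in $I$}.
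$$
This event depends only on $\gamma$ and $(V_j)_{j\in I}$. We omit the words ``within $I$'' when $I=[1,N]$.

\begin{lemm}\label{stab}
For $0<t\le1$ and $a\ge|J|$,
$$
\Pe\Big(J\text{ is not $t$-stable},\ \sum_{j\in J}X_j\le a\ \Big|\ \gamma,\ (V_j)_{j\notin J}\Big)\le Kta .
$$
\end{lemm}

\pf{Proof} Let $V'$ be obtained by subtracting $tR(\cdot-\gamma_j)$ from $V_j$ for each $j\in J$. Since $R$ is maximal at $0$, the path $\gamma$ is still the minimiser for $V'$, and $J$ is $t$-stable for $V'$. Put $Y=-\sum_JV_j(\gamma_j)$ and $s=t|J|R(0)$, so that $Y(V')=Y+s$. We claim that for all measurable $\Phi\ge0$,
\begin{equation}\label{boost}
\E\big[e^{-tY-ts/2}\,\Phi(V')\big]\le\E\Phi(V).
\end{equation}

First restrict the positions of paths at the times in $J$ to the grid $2^{-m}\Z^d$. On the event that the minimiser takes prescribed values on $J$, the map $V\mapsto V'$ is a nonrandom Cameron--Martin shift with density $e^{-tY-ts/2}$. It maps this event into itself. Applying \eqref{CM} and summing over the prescribed values gives \eqref{boost} for the restricted problem.

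As $m\to\infty$, the restricted minimisers converge to $\gamma$. Fatou's lemma gives \eqref{boost} for bounded continuous $\Phi\ge0$, and hence in general.

Let $\Phi_0\ge0$ be a bounded function of $\gamma$ and $(V_j)_{j\notin J}$, and let $\chi(y)=\min(1,(2-y/a)_+)$. Apply \eqref{boost} to $\Phi_0\chi(Y)\one_{\text{stable}}$. We get
\begin{align*}
\E[\Phi_0\chi(Y)\one_{\text{not stable}}]
&\le\E\Phi_0\cdot\sup_y\big(\chi(y)-\chi(y+s)e^{-ty-ts/2}\big)\\
&\le\E\Phi_0\cdot(s/a+2ta+ts/2)\le Kta\,\E\Phi_0 .
\end{align*}
Finally, $\chi(Y)=1$ when $\sum_JX_j\le a$. \qed

\subsection{Contraction in a window}

Let $\ell$ be large and $t=\ell^{-4/3}$. Cut $[1,N-1]$ into consecutive \emph{windows} of length $\ell$, ignoring the remainder. A window $J$ is \emph{tame} if $\sum_JX_j\le\ell^{7/6}$. It is \emph{good within $I$} if it is tame and $t$-stable within $I$.

By \eqref{Xi} and \eqref{apr}, with probability at least $1-e^{-N}$ the proportion of windows which are not tame is at most $K\ell^{-1/6}$. By Lemma~\ref{stab}, a window is tame but not $t$-stable with conditional probability at most $K\ell^{-1/6}$.

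\begin{lemm}\label{window}
Let $\ell\ge K$. Let $\gamma+\xi$ be a minimiser with $\delta:=D_a+D_{a'}\le\ell^{-9}$. Suppose that $J\subset(a,a']\subset I$ and that $J$ is good within $I$. Then $D_j\le\delta/4$ for some $j$ with $j,j+1\in J$.
\end{lemm}

\pf{Proof} By \eqref{trunc}, stability and \eqref{R},
$$
\Sigma:=\sum_J|\xi_j|^2\le K\delta/t .
$$
Let $0\le\chi_j\le1$ equal $1$ on the middle third $J'$ of $J$, vanish at both ends of $J$ and outside $J$, and satisfy $|\Delta\chi_j|\le4/\ell$.

Since $\gamma+\xi$ is a minimiser, the derivative $d\cE(\xi)[\chi^2\xi]$ is zero. Put $\mathsf M_j=D^2l_j(0)$. Replace $l_j$ and $q_j$ by their quadratic Taylor polynomials, and use the identity
$$
\langle\mathsf M_j\Delta(\chi\xi)_j,\Delta(\chi\xi)_j\rangle-\langle\mathsf M_j\Delta\xi_j,\Delta(\chi^2\xi)_j\rangle=(\Delta\chi_j)^2\langle\mathsf M_j\xi_j,\xi_{j-1}\rangle .
$$
The quadratic potential terms cancel, and we get
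$$
\cE(\chi\xi)=\cE(\chi\xi)-\tfrac12\,d\cE(\xi)[\chi^2\xi]\le K\ell^{-2}\Sigma+K\ell^{7/6}\Sigma^{3/2}\le K\ell^{-2}\Sigma .
$$
Applying stability to $\chi\xi$, we obtain $\sum_{J'}|\xi_j|^2\le K\delta/(t\ell)^2$. So some $j$ with $j,j+1\in J'$ satisfies
$$
D_j\le K\delta/(t^2\ell^3)=K\ell^{-1/3}\delta\le\delta/4 . \qquad\qed
$$

We use this lemma through the following \emph{shrinking procedure}. Apply it to the first and the last good window in $(a,a']$, and replace $a,a'$ by the two times obtained. Each such step uses two good windows and divides $D_a+D_{a'}$ by at least $2$.

\subsection{End of the proof}\

\pf{Proof of (i)} Choose $\ell=\ell(\eps)$ so large that, with probability at least $1-\eps$, at most one window in a hundred is not good. Put $\delta=\ell^{-9}$. Each of the intervals $(N/8,N/4)$ and $(3N/4,7N/8)$ then contains at least $N/(10\ell)$ good windows. Shrinking with these windows gives \eqref{poly} for large $N$. \qed

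\pf{Proof of (ii)} Group the windows into consecutive \emph{blocks} of $s=\fl{\sqrt N}$ windows. For a block $I$, let $u_I$ be the proportion of its windows which are tame but not $t$-stable within $I$. This r.v.\ depends only on $\gamma$ and the kicks in $I$. By Lemma~\ref{stab}, its conditional mean given $\gamma$ and the kicks in the preceding blocks is at most $K\ell^{-1/6}$. So Azuma's inequality applies to the sum of the $u_I$.

Call a block good if at least half of its windows are good within it. We can thus fix $\ell=\ell(d,\rho,\alpha)$ such that, with probability at least $1-Ke^{-c\sqrt N}$, at most one block in a hundred is not good.

Next, apply Lemma~\ref{stab} to single times, with $a=N$, and use \eqref{apr}. With probability at least $1-KN^{-2}$, every time in $[1,N]$ is $N^{-4}$-stable. We work on the intersection of these two events, with $N$ large.

Suppose that $\delta=D_a+D_{a'}\le N^{-6}$. By \eqref{trunc} and stability of single times,
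\begin{equation}\label{unif}
|\xi_j|^2\le KN^4\delta,\qquad a<j\le a' .
\end{equation}
Let $I=(i,i']$ be a good block with $a<i<i'<a'$. Then $D_i+D_{i'}\le KN^4\delta\le\ell^{-9}$. Shrinking inside $I$ gives a time $j$ with $j,j+1\in I$ and
$$
D_j\le2^{-\fl{s/4}}KN^4\delta\le\tfrac12\,2^{-s/5}\delta .
$$
So the shrinking procedure also works with good blocks in place of good windows, with a factor $2^{-s/5}$ at each step.

Each of the intervals $(N/4+1,N/3)$ and $(2N/3,3N/4-1)$ contains at least $N/(20\ell s)$ good blocks. Starting from \eqref{poly}, we therefore reach times $a<N/3$ and $a'>2N/3$ with
$$
D_a+D_{a'}\le N^{-6}\,2^{-N/(100\ell)} .
$$
Now \eqref{unif} gives \eqref{close} with $\lambda=(\log2)/(200\ell)$. \qed

\section{Proofs of the main results}\label{final}

By stationarity in time we may work on $[-N,0]$. For $\phi^0(x)=b\cdot x$, the function $g$ is constant. For a stationary solution it equals
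$$
g_N(y)=\psi_{-N}(y-Nv_b)-b\cdot y .
$$
Up to an additive constant, $g_N$ is independent of $W_1,\dots,W_N$. So the preceding estimates apply conditionally on $g_N$, whenever it is admissible.

The r.v.'s
$$
\Lambda_N=\sup_y\Big(|\psi_{-N}(y)-\psi_{-N}(0)-b\cdot y|-\frac{|y|}{4+4|v_b|}\Big)
$$
are finite and form a stationary sequence. If $\Lambda_N\le N/4$, then $g_N$ is admissible. This has two consequences.
\begin{itemize}
\item[(A1)] The function $g_N$ is admissible with probability tending to $1$.
\item[(A2)] A.s., for all large $N$ there is $N'\in[1.4N,1.9N]$ such that $g_{N'}$ is admissible.
\end{itemize}
For (A2), note that by the ergodic theorem, a.s.\ the set $\{N:\Lambda_N\le a\}$ has a positive density for some $a$.

In particular, the one-sided $\psi$-minimiser ending at $0$ is a.s.\ unique. We denote it by $\gamma$ in the moving frame. Below, $\lambda$ is the constant of Lemma~\ref{expo}; the theorems hold with $\lambda/2$.

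\pf{Proof of Theorem~\ref{sync}} Let $|\bar g-g|\le M$. Let $f(x)$ and $\bar f(x)$ be the minimal actions from $\eta_0=x$ for the terminal functions $g$ and $\bar g$. Up to a common affine function, these are the two solutions. The function
$$
\sigma(y)=f(0)-\nabla\cL(\gamma_1)\cdot y+\alpha|y|^2/2-f(y)
$$
is convex and nonnegative, and
$$
\sigma(y)+\sigma(-y)=\alpha|y|^2+2f(0)-f(y)-f(-y).
$$
For linear data this expression has mean $\alpha|y|^2$. For a stationary solution its law does not depend on $N$. In both cases $\max_{B_{r+2}}\sigma$ is tight, by convexity.

By semiconcavity, there are therefore tight r.v.'s $\Theta_N\ge1$, not depending on $\bar g$, which bound all supergradients of $\bar f(y)+\nabla\cL(\gamma_1)\cdot y$ on $B_{r+1}$.

Let $\eta=\gamma+\xi$ be a $\bar g$-minimiser with $|\eta_0|\le r$. The vector $\nabla\cL(\gamma_1)-\nabla\cL(\Delta\eta_1)$ is one of these supergradients, so $|\xi_1|\le r+\alpha\Theta_N$. Compare $\eta$ with the path which joins $\gamma$ at time $1$. By \eqref{split},
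$$
\cE(\xi\one_{(0,N]})\le2M+\alpha r(r+\alpha\Theta_N).
$$
The right side is tight. So (A1) and Lemmas~\ref{near} and~\ref{expo} give
\begin{equation}\label{conc}
\Pe\big(\text{all these minimisers, for all $\bar g$, satisfy \eqref{close}}\big)\longrightarrow1 .
\end{equation}

On this event, take $x,x'\in B_r$, a $g$-minimiser $\eta$ from $x$, and a $\bar g$-minimiser $\bar\eta$ from $x'$. Exchange their tails after the time $j=\fl{N/2}$. The sum of the two actions changes by at most $\alpha|\eta_j-\bar\eta_j||\eta_{j+1}-\bar\eta_{j+1}|$. Hence
$$
\bar f(x)+f(x')\le f(x)+\bar f(x')+4\alpha e^{-2\lambda N}.
$$
This bounds the oscillation of $f-\bar f$ on $B_r$ and proves the first inequality.

For the second one, apply the first on $B_{r+1}$ and put $h=f-\bar f-(f-\bar f)(0)$. On $B_{r+1}$ we have $|h|\le Ke^{-2\lambda N}$ and $|\nabla h|\le2\Theta_N$. Let $\chi$ be smooth, with $\one_{B_r}\le\chi\le\one_{B_{r+1}}$. The Laplacians of $f$ and $\bar f$ are measures bounded above by $\alpha d$, so $\int\chi\,|\mathrm{div}\nabla h|\le K(r)\Theta_N$. Integration by parts gives
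$$
\int\chi|\nabla h|^2\le K(r)\Theta_Ne^{-2\lambda N}.
$$
Use H\"older's inequality if $p\le2$, and interpolate with the $L_\infty$ bound if $p>2$. Since $\Theta_N$ is tight, the result follows. \qed

\pf{Proof of Theorem~\ref{main}} It suffices to consider integer $r$. Write the one-sided $\psi$-minimisers ending in $B_r$ as $\gamma+\xi$. Their restrictions to $[0,N]$ are $g_N$-minimisers. Call $N$ \emph{successful} if all of them satisfy \eqref{close}. By \eqref{conc}, a.s.\ infinitely many $N$ are successful.

By the Borel--Cantelli lemma, a.s.\ the conclusion of Lemma~\ref{expo}(ii) holds for all large $N$ such that $g_N$ is admissible. Let $N$ be large and successful, and take $N'$ from (A2). The time $a=\lceil N/3\rceil$ satisfies $a\le N'/4$ and
$$
D_a\le e^{-2\lambda N}\le(N')^{-6}.
$$
So \eqref{poly} holds for the horizon $N'$, with $a'=N'$. Hence $N'$ is successful.

Iterating, we obtain successful horizons whose intervals $[N/3,2N/3]$ cover a half-line. Thus $|\xi_j|\le e^{-\lambda j}$ for all large $j$, uniformly over our minimisers. At each of the finitely many remaining times, the minimisers stay in a bounded set, by coercivity of the action. \qed

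\pf{Proof of Corollary~\ref{reg}} A spatial translate of a stationary solution is a stationary solution for the translated forcing. By Fubini's theorem, it suffices to show that a.s.\ $\psi_0$ is $C^{1,1}$ near $0$. Since it is semiconcave, we only need semiconvexity.

By \eqref{Xi}, \eqref{apr} and (A2), a.s.\ $X_j\le j$ for large $j$. Apply Lemma~\ref{stab} to $J=\{j\}$ and let $N\to\infty$. For large $j$, take $t=j^{-3}$, $a=j$ and use the Borel--Cantelli lemma. For each of the other $j$, let $t\to0$. It follows that a.s.
$$
\cE(\zeta)\ge C^{-1}j^{-3}\min(|\zeta_j|^2,1)
$$
for all $j\ge1$ and all finitely supported $\zeta$ with $\zeta_0=0$. Averaging with the weights $j^{-2}$, we see that on such $\zeta$ the Hessian of $\cE$ at $0$ is at least $C^{-1}\sum_jj^{-5}|\zeta_j|^2$.

Consider the convex set
$$
\mathcal C=\{\xi:\ |\xi_j|\le\eps e^{-\lambda j/2}\text{ for all }j\ge0\}.
$$
On $\mathcal C$, formula \eqref{E} with $N=\infty$ is a convergent series. Its third derivatives at time $j$ are bounded by $Cj$. So for a small random $\eps$ and a large $C$, the function $\cE(\xi)+C|\xi_0|^2$ is convex on $\mathcal C$.

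As $x\to0$, the one-sided $\psi$-minimisers ending at $x$ converge pointwise to $\gamma$, because $\gamma$ is unique. By Theorem~\ref{main}, they belong to $\gamma+\mathcal C$ for small $|x|$. For such $x$,
$$
f(x)-f(0)+\nabla\cL(\gamma_1)\cdot x=\min\{\cE(\xi):\ \xi\in\mathcal C,\ \xi_0=x\}.
$$
Indeed, the inequality $\le$ follows by truncating $\xi$ at a large time $n$. The inequality $\ge$ follows by applying \eqref{split} at time $n$ to a minimiser ending at $x$, and letting $n\to\infty$.

A partial minimum of a convex function is convex. So $f(x)+C|x|^2$ is convex near $0$. Since $f$ and $\psi_0$ differ by an affine function, the corollary follows. \qed

\begin{thebibliography}{99}

\bibitem{Bak16} Y.~Bakhtin. Inviscid Burgers equation with random kick forcing in noncompact setting. \emph{Electron. J. Probab.} 21 (2016), no.~37, 1--50.

\bibitem{BCK14} Y.~Bakhtin, E.~Cator and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27 (2014), 193--238.

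\bibitem{BD25} Y.~Bakhtin and D.~Dow. Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} (2025).

\bibitem{BK18} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31 (2018), R93--R121.

\bibitem{BL19} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72 (2019), 536--619.

\bibitem{Bog98} V.~Bogachev. \emph{Gaussian Measures}. Amer. Math. Soc., 1998.

\bibitem{Bor18} A.~Boritchev. Exponential convergence to the stationary measure for a class of 1D Lagrangian systems with random forcing. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018), 109--123.

\bibitem{BK13} A.~Boritchev and K.~Khanin. On the hyperbolicity of minimizers for 1D random Lagrangian systems. \emph{Nonlinearity} 26 (2013), 65--80.

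\bibitem{CGGK93} J.~T.~Cox, A.~Gandolfi, P.~Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3 (1993), 1151--1169.

\bibitem{DH14} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325 (2014), 917--963.

\bibitem{EKMS00} W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151 (2000), 877--960.

\bibitem{GIKP05} D.~Gomes, R.~Iturriaga, K.~Khanin and P.~Padilla. Viscosity limit of stationary distributions for the random forced Burgers equation. \emph{Mosc. Math. J.} 5 (2005), 613--631.

\bibitem{IK03} R.~Iturriaga and K.~Khanin. Burgers turbulence and random Lagrangian systems. \emph{Comm. Math. Phys.} 232 (2003), 377--428.

\bibitem{IKZ} R.~Iturriaga, K.~Khanin and K.~Zhang. Exponential convergence of solutions for random Hamilton--Jacobi equations. arXiv:1703.10218.

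\bibitem{Jun} S.~Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

\bibitem{Kes63} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{KZ17} K.~Khanin and K.~Zhang. Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton--Jacobi equation. \emph{Comm. Math. Phys.} 355 (2017), 803--837.

\bibitem{Led01} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.

\bibitem{Li26} L.~Li. Global solutions for continuous-time Burgers equations and infinite-volume polymer measures. arXiv:2611.08355.

\bibitem{LN96} C.~Licea and C.~Newman. Geodesics in two-dimensional first-passage percolation. \emph{Ann. Probab.} 24 (1996), 399--410.

\bibitem{Mar02} J.~Martin. Linear growth for greedy lattice animals. \emph{Stochastic Process. Appl.} 98 (2002), 43--66.

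\bibitem{RA05} A.~Ruzmaikina and M.~Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. \emph{Ann. Probab.} 33 (2005), 82--113.

\end{thebibliography}
\end{document}
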